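\documentclass[a4paper]{article}

\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsfonts,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\db}{\overline{\partial}}
\DeclareMathOperator{\ham}{Ham}
\DeclareMathOperator{\aut}{Aut}
\DeclareMathOperator{\cl}{Cl}
\DeclareMathOperator{\rw}{RW}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sq}{sq}

\newtheorem{theoremintro}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defi}[theorem]{Definition}
\theoremstyle{definition}
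\newtheorem{ex}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\begin{document}

\title{Non-splitting of the classical limit and complex symplectic manifolds without star products}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that symplectic transformations cannot be lifted coherently to automorphisms of a star product. Every symplectic manifold carries a finitely generated group of Hamiltonian diffeomorphisms which lifts to no star product. In the holomorphic category, the existence theorem for star products itself fails. We construct compact complex symplectic manifolds of every even dimension at least six, and a non-compact one of dimension four, which admit no star product.
\end{abstract}

\noindent{\footnotesize {\bf Keywords:} Deformation quantization, Hamiltonian automorphisms, Holomorphic symplectic manifolds, Rozansky--Witten class, K3 surfaces.\\
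{\bf Mathematics Subject Classification (2020):} Primary 53D55, Secondary 32J18, 14J28, 57S05}

\tableofcontents

\section{Introduction}

This paper answers two existence questions in deformation quantization. The first asks whether a group of symplectomorphisms always acts on some star product. The second asks whether a complex symplectic manifold always carries a star product. Both require symplectic transformations to be quantized in a way compatible with composition, and in both cases the answer is no.

Every real symplectic manifold $(M,\omega)$ has a star product $*$, by the theorem of De Wilde--Lecomte \cite{DWL}, Omori--Maeda--Yoshioka \cite{OMY} and Fedosov \cite{Fed}. La Fuente-Gravy \cite{LFG} introduced the group $\ham(M,*)$ of its Hamiltonian automorphisms, together with the surjective classical limit
$$\cl:\ham(M,*)\rightarrow\ham(M,\omega).$$
So each Hamiltonian diffeomorphism can be quantized. Whether a whole group can be quantized is a question which goes back to Fedosov \cite{Fed}; see de Kleijn \cite{dK} and the survey \cite{Gutt}. It can when the group preserves a connection. On the negative side, the arguments of Groenewold \cite{Gro} and Vey \cite{Vey} concern Lie algebras. They do not apply to discrete groups, or to lifts which are not differentiable. We prove:

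\begin{theoremintro}\label{th:group}
Let $(M,\omega)$ be a symplectic manifold of positive dimension and $U\subset M$ a non-empty open set. There is a finitely generated group $\Gamma$ of Hamiltonian diffeomorphisms supported in $U$ whose action does not lift to an action by automorphisms of any star product on $(M,\omega)$.

In particular, $\cl:\ham(M,*)\rightarrow\ham(M,\omega)$ never splits, even as a map of abstract groups.
\end{theoremintro}

One may also try to lift the transition maps of a Darboux atlas. A coherent lift glues the Moyal products of the charts into a star product. On a real manifold, partitions of unity remove the obstructions. On a complex symplectic manifold $X$, Nest--Tsygan \cite{NT} obtained a star product when the maps $H^i(X,\C)\rightarrow H^i(X,\Oc)$, $i=1,2$, are onto, for example when $X$ is compact K\"ahler. Bezrukavnikov--Kaledin \cite{BK} proved the algebraic analogue. With no hypothesis on $X$, one can construct a weaker object, a stack of algebroids \cite{Kon,PS,BGNT}. To our knowledge, it has remained open whether a sheaf of algebras always exists. Our main result is:

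\begin{theoremintro}\label{th:hol}
For every $n\geq3$ there is a compact complex symplectic manifold of complex dimension $2n$ which admits no star product. There is also a non-compact one of complex dimension $4$.
\end{theoremintro}

Complex symplectic surfaces always have star products (Remark \ref{rem:surf}), so the existence theorem holds in complex dimension $2$ and in no higher dimension.

The invariant we use is the first Rozansky--Witten class $\rw(X)\in H^2(X,\Oc)$ \cite{Kap}. Its role in quantization was found in \cite{NT,BGNT}. Its non-vanishing rules out only the canonical quantization: it is non-zero on K3 surfaces, which do have star products. Indeed, it can be absorbed linearly by the second coefficient of the characteristic $2$-form, and quadratically by the first. The difficulty is to build a manifold on which every such absorption is impossible.

Theorem \ref{th:group} is proved in Section \ref{sect:group}. In Section \ref{sect:Fed}, we use Fedosov's formalism to derive the equation that $\rw(X)$ must satisfy. Theorem \ref{th:hol} is the union of Theorems \ref{th:compact} and \ref{th:four}, proved in the last two sections.

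\section{Star products and the Weyl algebra}

We fix our conventions and collect the standard local facts used later.

\subsection{Star products}

We write $\Lambda$ for the Poisson tensor of a symplectic form. A {\bf star product} on a real symplectic manifold $M$ is an associative product $F*G=\sum_{r\geq0}\nu^rC_r(F,G)$ on $C^\infty(M)[[\nu]]$ with unit $1$, where the $C_r$ are bidifferential operators, $C_0(F,G)=FG$ and $C_1(F,G)-C_1(G,F)=\{F,G\}$. Functions may take real or complex values. Isomorphisms are linear over the formal series in $\nu$, and $\aut(M,*)$ is the group of automorphisms.

A {\bf complex symplectic manifold} is a complex manifold $X$ with a closed non-degenerate holomorphic $2$-form $\omega$.

\begin{defi}
A {\bf star product} on $(X,\omega)$ is a sheaf $\mathcal A$ of $\C[[\nu]]$-algebras with $\mathcal A/\nu\mathcal A=\Oc$, which is locally isomorphic, compatibly with this identification, to $\Oc[[\nu]]$ with a product as above whose $C_r$ are holomorphic.
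\end{defi}

We do not ask for a global isomorphism of sheaves $\mathcal A\cong\Oc[[\nu]]$. In both categories, the following holds (see \cite{GR} for the smooth case and \cite{KS,NT} for the holomorphic one).
\begin{itemize}
\item An isomorphism of star products is the pull-back by a symplectomorphism, composed with a series $Id+\sum_{r\geq1}\nu^rT_r$ of differential operators.
\item On a small Darboux chart, every star product is isomorphic to the Moyal product by such a series.
\end{itemize}

\subsection{Automorphisms of the Weyl algebra}

The {\bf Weyl algebra} $W$ consists of the formal series in $y^1,\ldots,y^{2n}$ and $\nu$, with the Moyal product. Its centre consists of the series independent of $y$. We give the $y^i$ degree $1$ and $\nu$ degree $2$. Put
$$P^k(u,v):=\Lambda^{i_1j_1}\cdots\Lambda^{i_kj_k}\,\partial_{i_1}\cdots\partial_{i_k}u\ \partial_{j_1}\cdots\partial_{j_k}v .$$
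All continuous derivations of $W$ have the form
\begin{equation}\label{eq:moyal}
D_u:v\mapsto\frac1\nu[u,v]=\{u,v\}+\frac{\nu^2}{24}P^3(u,v)+\ldots,
\end{equation}
and $u$ is unique if $u|_{y=0}=0$.

For $k\geq1$, let $\U_k$ be the group of the $\exp D_u$ with $u$ of degree at least $k+2$. We identify $\U_k/\U_{k+1}$ with the homogeneous elements of degree $k+2$ modulo the centre, and call the image of an element its {\bf leading term}. The group commutator maps $\U_k\times\U_l$ to $\U_{k+l}$ and induces (\ref{eq:moyal}) on leading terms.

\begin{lemma}\label{lem:autW}
A continuous automorphism $A$ of $W$ is the product of a linear symplectic map and an element of $\U_1$. If $A=Id$ modulo $\nu$, then $A=\exp D_u$ with $u\in\nu W$.
\end{lemma}

\begin{proof}
In the second case, $\log A$ is a derivation divisible by $\nu$. It equals $D_u$ with $u\in\nu W$ and $u|_{y=0}=0$, so $A\in\U_1$. In general, $A$ reduces modulo $\nu$ to a formal symplectomorphism. This is the product of a linear one and of $\exp\{h,\cdot\}$ for some $h$ of order at least $3$. Dividing $A$ by the linear map and by $\exp D_h$ brings us to the second case.
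\end{proof}

In particular, conjugation by $A$ acts on leading terms through the linear part of $A$.

\section{Lifting groups of Hamiltonian diffeomorphisms}\label{sect:group}

Here we prove Theorem \ref{th:group}. We show that finitely many group relations force a lift to behave, on low order jets at one point, like a lift of Lie algebras. A variant of Groenewold's identity \cite{Gro} then gives a contradiction.

Choose a Darboux ball in $U$ centred at $0$. Let $G$ be the group of Hamiltonian diffeomorphisms generated by Hamiltonians with compact support in the ball. It acts on functions by $g\cdot F=F\circ g^{-1}$. For $k\geq1$, let $G_k$ consist of the elements which fix $0$ and act on Taylor series at $0$ by $\exp\{h,\cdot\}$, with $h$ of order at least $k+2$. The part of degree $k+2$ of $h$ is again called the leading term. By Borel's lemma, every such series $h$ occurs. We put $G_\infty:=\bigcap_kG_k$.

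\begin{defi}
A {\bf lift} of a subgroup $\Gamma\subset G$ is a homomorphism $s:\Gamma\rightarrow\aut(M,*)$, for some star product $*$, such that $s(g)F=g\cdot F$ modulo $\nu$.

A property of lifts is {\bf forced} if there is a finite subset of $G$ such that the property holds for every lift, to every star product, of every subgroup containing this subset.
\end{defi}

A finite conjunction of forced properties is forced. If $g$ fixes a point $x$, then $s(g)$ acts on Taylor series at $x$. Using a local isomorphism of $*$ with the Moyal product, we obtain an automorphism $s_x(g)$ of $W$.

The first step is a locality argument in the spirit of Peetre's theorem \cite{Pee}.

\begin{lemma}\label{lem:flat}
For $g\in G_\infty$, the equality $s_0(g)=Id$ is forced.
\end{lemma}

\begin{proof}
Assume first that $g$ is the identity on an open set whose closure contains $0$. In this set, choose disjoint balls $B_j$ shrinking to $0$, with centres $x_j\neq0$. Let $\chi_j$ be a function supported in $B_j$ and equal to $1$ near $x_j$. Take linear forms $l_1,\ldots,l_N$ whose squares span the quadratic forms. If $\epsilon_j>0$ decreases fast enough, the functions
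$$H_i(x):=\sum_j\epsilon_j\,\chi_j(x)\,l_i(x-x_j)^2$$
are smooth. Their time-one maps $h_i\in G$ commute with $g$ and fix each $x_j$.

Let $s$ be a lift of a group containing $g,h_1,\ldots,h_N$. By Lemma \ref{lem:autW}, $s_{x_j}(g)=\exp D_u$ with $u\in\nu W$ and $u|_{y=0}=0$. Suppose $u=\nu^kF+O(\nu^{k+1})$ with $F\neq0$. As $s(g)$ commutes with $s(h_i)$, the series $F$ is invariant under $\exp(\epsilon_j\{l_i^2,\cdot\})$. This map is unipotent in each degree, so $\{l_i^2,F\}=0$ for all $i$. Thus $F$ is invariant under the symplectic group, hence constant, hence zero. This contradiction shows $s_{x_j}(g)=Id$. So, for every function $K$, the series $s(g)K-K$ is flat at all the $x_j$, and therefore at $0$.

Now take any $g\in G_\infty$. Near $0$ it has a generating function $\Phi$, flat at $0$:
$$g(x)-x=X_\Phi\Big(\frac{x+g(x)}2\Big).$$
Let $\chi$ be smooth away from $0$, homogeneous of degree zero, equal to $0$ on one open cone and to $1$ on another. Then $\chi\Phi$ is smooth and flat at $0$. Cutting it off in a small enough ball, we get a $C^2$-small generating function of an element $g_1\in G$. Each of $g_1$ and $g_1^{-1}g$ is the identity on an open set accumulating at $0$, so the first case applies to both.
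\end{proof}

\begin{lemma}\label{lem:filt}
For $k\geq1$ and $g\in G_k$, the property $s_0(g)\in\U_k$ is forced.
\end{lemma}

\begin{proof}
The case $k=1$ follows from Lemma \ref{lem:autW}. Assume the statement for $k$ and let $g\in G_{k+1}$. Fix $e_1,\ldots,e_N\in G_1$ whose leading terms $f_1,\ldots,f_N$ span the cubic forms. For $j\geq3$, every form of degree $j+1$ is a sum $\sum_i\{f_i,u_i\}$ with $u_i$ of degree $j$. Indeed, these sums form a non-zero submodule of an irreducible representation of the symplectic group.

Consider the product of commutators $\prod_i[e_i,\exp\{h_i,\cdot\}]$, for formal series $h_i$ of order at least $k+2$. Adding forms $u_i$ of degree $j$ to the $h_i$ changes its logarithm by $\sum_i\{f_i,u_i\}$, up to terms of degree greater than $j+1$. We can therefore choose the $h_i$, degree by degree, so that the product is the Taylor expansion of $g$. Realizing the $h_i$ by elements $g_i\in G_k$, we obtain
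$$g=[e_1,g_1]\cdots[e_N,g_N]\,g_\infty,\qquad g_\infty\in G_\infty .$$
We conclude by the induction hypothesis and Lemma \ref{lem:flat}.
\end{proof}

\begin{lemma}\label{lem:cube}
Let $g\in G_1$ have leading term $l^3$, where $l\neq0$ is linear. It is forced that $s_0(g)$ has leading term $l^3$.
\end{lemma}

\begin{proof}
The leading term of $s_0(g)$ is $l^3+\nu v$ for some linear form $v$. Choose $A\in G$ which is linear near $0$, with eigenvalues in $\{2,\frac12,1\}$ and $A\cdot l=2l$. Then $AgA^{-1}g^{-8}\in G_2$. Lemma \ref{lem:filt} forces $A\cdot v=8v$, so $v=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:group}]
Let $q,p$ be two of the coordinates, with $\{q,p\}=1$. We have
$$6q^2p=(q+p)^3-(q-p)^3-2p^3,\qquad 6qp^2=(q+p)^3+(q-p)^3-2q^3 .$$
Multiplying elements as in Lemma \ref{lem:cube} and their inverses, we find $a,b,c,d\in G_1$ with leading terms $q^3$, $6q^2p$, $6qp^2$, $p^3$, whose images under $s_0$ are forced to have the same leading terms.

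By (\ref{eq:moyal}), the leading terms of $s_0([c,d])$ and $s_0([b,d])$ are then $18p^4$ and $36qp^3$, since we work modulo the centre. Those of $s_0([a,[c,d]])$ and $s_0([b,[b,d]])$ are
$$\frac1\nu[q^3,18p^4]=216\,q^2p^3+108\,\nu^2p,\qquad
\frac1\nu[6q^2p,36qp^3]=1080\,q^2p^3-324\,\nu^2p .$$
Set $w:=[a,[c,d]]^5\,[b,[b,d]]^{-1}$. Since $5\cdot216=1080$, we have $w\in G_4$, and Lemma \ref{lem:filt} forces $s_0(w)\in\U_4$. But the class of $s_0(w)$ in $\U_3/\U_4$ is $864\,\nu^2p\neq0$.

Hence a contradiction is forced, and the corresponding finite subset of $G$ generates a group $\Gamma$ with no lift.
\end{proof}

\section{The obstruction in Fedosov's formalism}\label{sect:Fed}

From here on, $(X,\omega)$ is a complex symplectic manifold. Contraction with $\Lambda$ maps $(2,2)$-forms to $(0,2)$-forms and commutes with $\db$. Let $\ch_2(T_X)\in H^2(X,\Omega^2)$ be the second Chern character in Dolbeault cohomology. We define
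$$\rw(X):=i(\Lambda)\ch_2(T_X)\in H^2(X,\Oc).$$
If $B$ is a closed smooth complex $2$-form with $B^{0,2}=0$, then $B^{1,1}$ is $\db$-closed, and we set
$$\sq(B):=\big[i(\Lambda)(B^{1,1}\wedge B^{1,1})\big]\in H^2(X,\Oc).$$
This only depends on the class of $B^{1,1}$ in $H^1(X,\Omega^1)$. In particular, $\sq(B+d\gamma)=\sq(B)$ when $\gamma$ has type $(1,0)$.

The next computation follows the method of Nest--Tsygan \cite{NT}; see also \cite{BGNT}. We give it because we need the equation for an arbitrary star product.

\begin{prop}\label{prop:obs}
If $X$ has a star product, there are closed smooth complex $2$-forms $B$ and $C$ on $X$, with $B^{0,2}=0$, such that
\begin{equation}\label{eq:obs}
\rw(X)=[C^{0,2}]+\sq(B).
\end{equation}
\end{prop}

\begin{proof}
The jets of sections of $\mathcal A$ form a bundle of algebras. In a Darboux chart $(z^i)$ where $\mathcal A$ is the Moyal product, Taylor expansion identifies its fibres with $W$. By Lemma \ref{lem:autW}, its transition functions are those of the Weyl bundle $\W$ associated with $T_X$, multiplied by maps with values in $\U_1$. The quotients $\U_k/\U_{k+1}$ are vector spaces. So partitions of unity give, degree by degree, a smooth isomorphism from the jet bundle to $\W$ which is a $\U_1$-valued map $\exp D_u$ in each chart.

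The jet bundle has a flat connection for which jets of sections of $\mathcal A$ are parallel. In a chart it is $d-\delta$, where $\delta:=dz^i\wedge\partial/\partial y^i$. On $\W$ it becomes $\D=\exp(D_u)(d-\delta)\exp(-D_u)$. Separating the terms according to their effect on the degree, we get
$$\D=-\delta+\nabla+\frac1\nu[r,\cdot\,].$$
Here $r$ is a global $\W$-valued $1$-form of degree at least $3$, normalized by $r|_{y=0}=0$, and $\nabla$ is induced by a connection on $T_X$ preserving $\omega$. In a chart, $\nabla-d$ comes from the commutator of $\delta$ with $D_u$, so $\nabla^{0,1}=\db$. Write $\nabla^2=\frac1\nu[R,\cdot\,]$ with $R$ quadratic in $y$. Then $R^{0,2}=0$.

Since $\D^2=0$, the $2$-form
$$\Omega:=R-\delta r+\nabla r+\frac1{2\nu}[r,r]$$
is central, and it is closed by the Bianchi identity. Thus $\Omega=\nu\Omega_1+\nu^2\Omega_2+\ldots$ with closed scalar forms $\Omega_k$.

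Write the part of $r$ of degree $3$ and type $(0,1)$ as $a+\nu b$, with $a$ cubic and $b$ linear in $y$. The terms of degree $2$ of $\Omega$ give
\begin{equation}\label{eq:deg2}
\Omega_1^{0,2}=0,\qquad \Omega_1^{1,1}=-\delta b,\qquad R^{1,1}=\delta a .
\end{equation}
Now consider the terms of degree $4$ and type $(0,2)$, at $y=0$. The form $\delta r$ has no $(0,2)$-part and $\nabla r$ vanishes at $y=0$. So (\ref{eq:moyal}) gives
\begin{equation}\label{eq:deg4}
\Omega_2^{0,2}=\frac12P^1(b,b)+\frac1{48}P^3(a,a).
\end{equation}

By (\ref{eq:deg2}), $P^1(b,b)$ is a constant multiple of $i(\Lambda)(\Omega_1^{1,1}\wedge\Omega_1^{1,1})$. Also, as an endomorphism, $R^{1,1}$ has matrix $\pm\Lambda^{il}dz^k\wedge\partial_l\partial_j\partial_ka$. Hence $i(\Lambda)\tr(R^{1,1}\wedge R^{1,1})$ is a non-zero constant multiple of $P^3(a,a)$. It represents a non-zero constant multiple of $\rw(X)$. Therefore (\ref{eq:deg4}) gives (\ref{eq:obs}), where $B$ and $C$ are constant multiples of $\Omega_1$ and $\Omega_2$.
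\end{proof}

\begin{ex}\label{ex:K3}
Let $(S,\sigma)$ be a K3 surface. Then $i(\Lambda):\Omega^2\rightarrow\Oc$ is an isomorphism and $\int_S\ch_2(T_S)=-24$. So $\rw(S)$ is a non-zero multiple of $[\overline\sigma]$. Equation (\ref{eq:obs}) can be solved with $B=0$ and $C$ a multiple of $\overline\sigma$. It can also be solved with $C=0$ and $B$ a multiple of a K\"ahler form.
\end{ex}

We will test (\ref{eq:obs}) on coisotropic submanifolds, using the following lemma.

\begin{lemma}\label{lem:sq}
\begin{enumerate}
\item On a compact K\"ahler manifold, an exact $2$-form without $(0,2)$-part is the differential of a $(1,0)$-form.
\item Let $Y\subset X$ be a coisotropic complex submanifold. Let $p:Y\rightarrow Z$ be a holomorphic submersion onto a complex symplectic manifold, possibly a point, with $\omega|_Y=p^*\omega_Z$. Suppose $B|_Y=p^*B_0+d\gamma$, with $\gamma$ of type $(1,0)$. Then $\sq(B)|_Y=p^*\sq(B_0)$.
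\end{enumerate}
\end{lemma}

\begin{proof}
For point 1, the $(0,1)$-part of a primitive is $\db$-closed. By Hodge theory it is the $(0,1)$-part of a closed form, which we subtract.

For point 2, extend $\gamma$ to a smooth $(1,0)$-form on $X$ and subtract its differential from $B$. We may then assume $\gamma=0$. For $v\in T^{0,1}Y$, the $(1,0)$-covector $i(v)B$ of $X$ restricts on $Y$ to the pull-back of $i(p_*v)B_0$. By linear symplectic reduction, if two covectors of $X$ restrict on $Y$ to $p^*\xi$ and $p^*\xi'$, then their pairing under $\Lambda$ is $\Lambda_Z(\xi,\xi')$. So the identity holds for the forms themselves.
\end{proof}

\begin{cor}\label{cor:lag}
Let $Y\subset X$ be a compact K\"ahler Lagrangian submanifold such that the restriction $H^2(X,\C)\rightarrow H^2(Y,\C)$ is zero. If $X$ has a star product, then $\rw(X)|_Y=0$.
\end{cor}

\begin{proof}
In (\ref{eq:obs}), both $B|_Y$ and $C|_Y$ are exact. So $[C^{0,2}]|_Y=0$, and $\sq(B)|_Y=0$ by Lemma \ref{lem:sq}.
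\end{proof}

\begin{rem}\label{rem:surf}
We recall why a star product exists when $H^2(X,\C)\rightarrow H^2(X,\Oc)$ is onto. An algebroid quantization \cite{Kon,BGNT} is given, on a good Stein cover, by local star products and isomorphisms satisfying $g_{ij}g_{jk}=\mathrm{Ad}(a_{ijk})g_{ik}$, for a $2$-cocycle $a_{ijk}=1+O(\nu)$. The lowest order term of $a_{ijk}-1$ is a cocycle of $\Oc$, hence a constant cocycle plus a coboundary. The first is removed by a central factor in $a_{ijk}$, the second by an inner modification of $g_{ij}$. Iterating, we reach $a_{ijk}=1$.

This covers all connected surfaces. In the compact case the Fr\"olicher spectral sequence degenerates \cite[Chapter IV]{BHPV}, and in the non-compact case $H^2(X,\Oc)=0$ \cite{Siu}.
\end{rem}

\section{Compact manifolds without star product}\label{sect:compact}

We build a manifold out of several K3 surfaces, with enough monodromy to destroy both solutions of Example \ref{ex:K3}. One ingredient is Kodaira's family of twists of an elliptic surface \cite[Chapter V]{BHPV}, also known as a degenerate twistor family \cite{Ver}. Circle bundles over families of K3 surfaces with monodromy were used in real symplectic geometry by Kotschick \cite{Kot}.

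\subsection{A family of K3 surfaces over an elliptic curve}

Let $f:S\rightarrow\PP^1$ be the minimal elliptic surface with equation
$$y^2+(1+z-z^2)xy+(z^2-z^3)y=x^3+(z^2-z^3)x^2 .$$
It is a K3 surface with three fibres of type $I_7$ and three of type $I_1$, and $(0,0)$ is a section of order $7$. Let $\sigma$ be a holomorphic symplectic form on $S$. Translation by this section is a symplectic automorphism $\rho$ of order $7$. The invariant part of $H^2(S,\C)$ under such an automorphism has dimension $4$. For these facts, see \cite{Nik,GS}.

Let $F$ be the class of a fibre and $h$ a $\rho$-invariant ample class. The classes $\sigma,\overline\sigma,F,h$ are invariant and independent. Hence
\begin{equation}\label{eq:inv}
H^2(S,\C)^\rho=\langle\sigma,\overline\sigma,F,h\rangle,\qquad
H^2(S,\C)^\rho\cap F^\perp=\langle\sigma,\overline\sigma,F\rangle .
\end{equation}
The plane $\langle\sigma,\overline\sigma\rangle$ is the orthogonal of $\langle F,h\rangle$ in $H^2(S,\C)^\rho$, so it is defined over $\Q$.

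A $(1,0)$-form $\beta$ on an open set $U\subset\PP^1$ defines a vertical vector field $\xi$ by $i(\xi)\sigma=f^*\beta$. Let $e(\beta)$ be its time-one flow on $f^{-1}(U)$. These maps commute with each other and with $\rho$. When $\beta$ is holomorphic, $e(\beta)$ is a holomorphic symplectomorphism. Let $\J$ be the sheaf of automorphisms which are locally of this form, that is, of translations by sections of the identity components of the fibres. Kodaira's exponential sequence \cite[Section V.9]{BHPV} reads
\begin{equation}\label{eq:kod}
0\rightarrow R^1f_*\Z\rightarrow R^1f_*\Oc\cong\Omega^1_{\PP^1}\stackrel{e}{\longrightarrow}\J\rightarrow0 .
\end{equation}

Put $U_0:=\PP^1\setminus\{\infty\}$, $U_1:=\PP^1\setminus\{0\}$ and $\vartheta:=dz/z$. The flow of $\xi$ preserves $\sigma$. So the pull-back of $\sigma$ by the map $(x,\tau)\mapsto e(\tau\vartheta)x$, defined on $f^{-1}(U_0\cap U_1)\times\C$, is
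\begin{equation}\label{eq:pull}
\sigma+d\tau\wedge\vartheta .
\end{equation}

\begin{lemma}\label{lem:lattice}
There are a lattice $L\subset\C$ and homomorphisms $t_i:L\rightarrow\J(U_i)$, $i=0,1$, such that $t_1(\lambda)=e(\lambda\vartheta)\,t_0(\lambda)$ over $U_0\cap U_1$.
\end{lemma}

\begin{proof}
The integral classes in $\langle\sigma,\overline\sigma\rangle$ project onto a lattice in
$$H^2(S,\Oc)=H^1(\PP^1,R^1f_*\Oc)=\C\,[\vartheta].$$
Call it $L[\vartheta]$. These classes vanish on all components of all fibres. By the Leray spectral sequence, they define elements of $H^1(\PP^1,R^1f_*\Z)$. By (\ref{eq:kod}), the \v Cech cocycle $e(\lambda\vartheta)$ of $\J$ is then a coboundary for each $\lambda\in L$. Choose $t_0,t_1$ on a basis of $L$ and extend them multiplicatively.
\end{proof}

Glue $f^{-1}(U_0)\times\C$ to $f^{-1}(U_1)\times\C$ by $(x,\tau)\mapsto(e(\tau\vartheta)x,\tau)$. We obtain a proper holomorphic family of symplectic surfaces $(S_\tau,\sigma_\tau)$, with $S_0=S$. Fix a non-zero homomorphism $\chi:L\rightarrow\Z/7\Z$ and let $\lambda\in L$ act on the $i$-th chart by
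\begin{equation}\label{eq:action}
(x,\tau)\mapsto\big(\rho^{\chi(\lambda)}t_i(\lambda)x,\ \tau+\lambda\big).
\end{equation}
By Lemma \ref{lem:lattice}, this action respects the gluing. The quotient is a family $\mathcal S\rightarrow E:=\C/L$ with fibre $S$ over $0$.

\begin{lemma}\label{lem:mono}
The monodromy $M_\lambda$ of $\mathcal S$ along $\lambda\in L$ is an isometry of $H^2(S,\C)$ fixing $F$. For a constant $c\neq0$, it satisfies
$$M_\lambda\sigma=\sigma+c\lambda F,\qquad M_\lambda\overline\sigma=\overline\sigma+\overline{c\lambda}\,F .$$
Its semisimple part is $(\rho^*)^{-\chi(\lambda)}$.
\end{lemma}

\begin{proof}
Let $\kappa$ be a smooth function on $\PP^1$, equal to $0$ near $0$ and to $1$ near $\infty$. The maps $e(-\tau\kappa\vartheta)$ over $U_0$ and $e(\tau(1-\kappa)\vartheta)$ over $U_1$ glue to diffeomorphisms $\psi_\tau:S\rightarrow S_\tau$. By (\ref{eq:pull}), $\psi_\tau^*\sigma_\tau=\sigma-\tau\,d\kappa\wedge\vartheta$. The class of this form is $\sigma+c\tau F$, with $c=\pm2\pi i$.

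Let $g_\lambda:S\rightarrow S_\lambda$ be the symplectomorphism (\ref{eq:action}). Then $M_\lambda=(g_\lambda^{-1}\psi_\lambda)^*$, which gives the formulas. Moreover, $g_\lambda^{-1}\psi_\lambda=\rho^{-\chi(\lambda)}u$, where $u$ commutes with $\rho$ and has the form $e(\beta)$ locally over $\PP^1$, with $\beta$ smooth. Locally over $\PP^1$, the map $u$ is thus fibrewise isotopic to the identity. It acts trivially on the sheaves $R^jf_*\C$, hence unipotently on $H^2(S,\C)$.
\end{proof}

\subsection{The symplectic manifold}

Fix $m\geq2$. For $(i_1,\ldots,i_m)\in\{0,1\}^m$, consider the manifold
$$f^{-1}(U_{i_1})\times\cdots\times f^{-1}(U_{i_m})\times\C\times\C^*,$$
with points $(x_1,\ldots,x_m,\tau,w)$ and symplectic form
$$\omega:=\sum_{j=1}^m j\,\sigma_j+d\tau\wedge\frac{dw}{w}.$$
From now on, an index $j$ denotes pull-back from the $j$-th factor. We glue the chart with $i_j=0$ to the one with $i_j=1$ by
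$$x_j\mapsto e(\tau\vartheta)x_j,\qquad w\mapsto z_j^{-j}\,w,$$
leaving the other variables unchanged. These maps commute for different $j$, and they preserve $\omega$ by (\ref{eq:pull}).

The group $L\times\Z$ acts on the glued manifold and preserves $\omega$. The lattice acts by (\ref{eq:action}) on $\tau$ and on all the $x_j$, and fixes $w$. The generator of $\Z$ acts by $w\mapsto2w$. Let $X_m$ be the quotient. It is a principal bundle
$$p:X_m\rightarrow\mathcal Z:=\mathcal S\times_E\cdots\times_E\mathcal S$$
whose group is the elliptic curve $T:=\C^*/2^{\Z}$. So $(X_m,\omega)$ is a compact connected complex symplectic manifold of dimension $2m+2$.

Let $Y\subset X_m$ be the hypersurface over $0\in E$. It is a principal $T$-bundle $p:Y\rightarrow Z:=S^m$, and $\omega|_Y=p^*\omega_Z$ with $\omega_Z:=\sum_jj\sigma_j$. More precisely, $Y$ is the quotient by $2^\Z$ of the complement of the zero section in a line bundle on $Z$. The Chern class of this bundle is $\pm\eta$, where $\eta:=\sum_jjF_j$.

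Choose a Hermitian metric on this line bundle and put $\alpha:=\partial\log\|w\|^2$ and $V:=w\,\partial/\partial w$. Then $\alpha$ is a $T$-invariant $(1,0)$-form on $Y$, with $\alpha(V)=1$ and $\db\overline\alpha=0$. As a smooth manifold, $Y$ is the product of $S^1$ with the unit circle bundle. Since $H^1(Z,\C)=0$ and $\eta\neq0$, the Gysin sequence gives
\begin{equation}\label{eq:gysin}
H^1(Y,\C)=\C\,[\alpha+\overline\alpha],\qquad p^*:H^2(Z,\C)/\C\eta\stackrel{\sim}{\longrightarrow}H^2(Y,\C).
\end{equation}

\begin{lemma}\label{lem:classes}
If $b\in H^2(Z,\C)$ and $p^*b$ is the restriction of a class of $X_m$, then $b$ is a linear combination of $\omega_Z$, $\overline\omega_Z$ and $F_1,\ldots,F_m$.
\end{lemma}

\begin{proof}
Write $b=(b_1,\ldots,b_m)$ in $H^2(Z,\C)=H^2(S,\C)^m$. By (\ref{eq:gysin}), $b$ is invariant modulo $\eta$ under the diagonal action of each $M_\lambda$. It is then invariant modulo $\eta$ under the semisimple part of $M_\lambda$, hence under $\rho^*$. As $\rho^*$ has finite order and fixes $\eta$, each $b_j$ is $\rho$-invariant.

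We have $M_\lambda b_j-b_j\in\C F$, and $F$ is orthogonal to $F$ and $\sigma$. Therefore
$$b_j\cdot\sigma=M_\lambda b_j\cdot M_\lambda\sigma=b_j\cdot\sigma+c\lambda\ b_j\cdot F,$$
so $b_j\cdot F=0$. By (\ref{eq:inv}), $b_j=a_j\sigma+a'_j\overline\sigma+a''_jF$. The invariance of $b$ now says
$$\sum_j\big(c\lambda\,a_j+\overline{c\lambda}\,a'_j\big)F_j\in\C\eta\qquad\textrm{for all }\lambda\in L .$$
The pairs $(c\lambda,\overline{c\lambda})$ span $\C^2$. So $(a_j)$ and $(a'_j)$ are both multiples of $(1,2,\ldots,m)$.
\end{proof}

\subsection{Evaluation of the obstruction}

We now restrict each term of (\ref{eq:obs}) to $Y$.

\begin{lemma}\label{lem:rwY}
The map $p^*:H^2(Z,\Oc)\rightarrow H^2(Y,\Oc)$ is injective, and $\rw(X_m)|_Y$ is a non-zero multiple of $p^*\sum_jj^{-1}[\overline\sigma_j]$.
\end{lemma}

\begin{proof}
Suppose $p^*\zeta=\db\gamma$, for a $(0,2)$-form $\zeta$ on $Z$. After averaging over $T$, we have $\gamma=p^*\gamma_0+(p^*\varphi)\,\overline\alpha$. Contracting $p^*\zeta=\db\gamma$ with $\overline V$ gives $\db\varphi=0$. Hence $\zeta=\db\gamma_0$, which proves injectivity.

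The tangent bundle of $X_m$ has a filtration with quotients $\Oc$, $p^*T_{\mathcal Z/E}$ and $\Oc$. So $\ch_2(T_{X_m})=p^*\ch_2(T_{\mathcal Z/E})$. In the charts, one sees that the Poisson tensor of $X_m$ projects to the bivector $\sum_jj^{-1}\Lambda_j$ on $\mathcal Z$, which is tangent to the fibres of $\mathcal Z\rightarrow E$. It follows that
$$\rw(X_m)|_Y=p^*\rw(Z)=p^*\sum_jj^{-1}\rw(S)_j ,$$
and we apply Example \ref{ex:K3}.
\end{proof}

\begin{lemma}\label{lem:sqY}
If $B$ is a closed $2$-form on $X_m$ with $B^{0,2}=0$, then $\sq(B)|_Y=0$.
\end{lemma}

\begin{proof}
The compact connected complex group $T$ acts holomorphically, hence trivially, on the finite dimensional space $H^1(X_m,\Omega^1)$. So averaging over $T$ does not change $\sq(B)$, and we may assume that $B$ is invariant. Put $B_Y:=B|_Y$.

The $1$-form $i(V)B_Y$ is closed and invariant. By (\ref{eq:gysin}), it equals $k(\alpha+\overline\alpha)+d\varphi$, for a constant $k$ and an invariant function $\varphi$. Evaluating on $V$ gives $k=0$. In the same way, $i(\overline V)B_Y=d\varphi'$. This last form has type $(1,0)$, so $\varphi'$ is holomorphic and therefore constant.

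The closed form $B_Y+d(\varphi\alpha)$ is thus annihilated by $i(V)$ and $i(\overline V)$. It equals $p^*B_0$ for a closed form $B_0$ on $Z$ with $B_0^{0,2}=0$. By point 2 of Lemma \ref{lem:sq}, $\sq(B)|_Y=p^*\sq(B_0)$.

Lemma \ref{lem:classes} applies to $[B_0]$, and the coefficient of $\overline\omega_Z$ vanishes because $B_0^{0,2}=0$. By point 1 of Lemma \ref{lem:sq}, we may compute $\sq(B_0)$ after replacing $B_0$ by a combination of $\omega_Z$ and of pull-backs of area forms from the $m$ copies of $\PP^1$. Since $\{z_i,z_j\}=0$ for all $i$ and $j$, the result is zero.
\end{proof}

\begin{theorem}\label{th:compact}
For $m\geq2$, the compact complex symplectic manifold $X_m$, of dimension $2m+2$, admits no star product.
\end{theorem}

\begin{proof}
Suppose it has one, and restrict (\ref{eq:obs}) to $Y$. The term $\sq(B)$ disappears by Lemma \ref{lem:sqY}. By (\ref{eq:gysin}) and Lemma \ref{lem:classes}, $[C^{0,2}]|_Y$ is a multiple of $p^*[\overline\omega_Z]$. Lemma \ref{lem:rwY} then gives a constant $k$ with
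$$\sum_{j=1}^m\frac1j\,[\overline\sigma_j]=k\sum_{j=1}^mj\,[\overline\sigma_j]\qquad\textrm{in }H^2(Z,\Oc).$$
The classes $[\overline\sigma_j]$ are independent. So $k=1$ and $k=\frac14$, a contradiction.
\end{proof}

\section{An example in dimension four}\label{sect:four}

We start from a fourfold containing a Lagrangian surface on which $\rw$ does not vanish. We then kill the second homology of that surface by gluing in open subsets of $\C^4$, so that Corollary \ref{cor:lag} applies.

\begin{defi}
A {\bf standard surface} in a complex symplectic fourfold is a real analytic embedded $2$-sphere or $2$-torus which is totally real and on which $\omega$ vanishes.
\end{defi}

\begin{lemma}\label{lem:standard}
A standard surface has a neighbourhood which is symplectomorphic to an open subset of $\C^4$.
\end{lemma}

\begin{proof}
A thin complexification $\Sigma_\C$ of a standard surface $\Sigma$ is a Stein Lagrangian submanifold. Its tangent bundle has a holomorphic Lagrangian complement, and it has a holomorphic tubular neighbourhood \cite[Chapter 3]{For}. Moser's argument then identifies a neighbourhood of $\Sigma$ with a neighbourhood of $\Sigma$ in $T^*\Sigma_\C$, as in the proof of Weinstein's Lagrangian neighbourhood theorem. This model only depends on the real analytic surface $\Sigma$. So it suffices to find one standard torus and one standard sphere in $\C^4=T^*\C^2$.

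The torus $S^1\times S^1$ in the zero section is standard. For the sphere, Whitney's map $(x_1,x_2,x_3)\mapsto(x_1,x_2;\,x_3x_1,x_3x_2)$ is a Lagrangian immersion of the complex quadric $\sum x_i^2=1$. It identifies only the two points $(0,0,\pm1)$. Restrict it to $g(S^2)$, where $g\in SO(3,\C)$ is such that $g^{-1}(0,0,1)$ is not real.
\end{proof}

Let $A$ be an abelian surface, $Y$ its blow-up at the sixteen $2$-torsion points and $K:=Y/\pm1$ the Kummer surface. Choose symplectic forms $\sigma_A$ and $\sigma_K$ with the same pull-back to $Y$. The two natural maps embed $Y$ as a Lagrangian submanifold of
$$X_0:=(A\times K,\ \sigma_K-\sigma_A).$$
Since $T_A$ is trivial, Example \ref{ex:K3} shows that $\rw(X_0)$ is a non-zero multiple of $[\overline\sigma_K]$. The pull-back of $\overline\sigma_K$ to the K\"ahler surface $Y$ is a non-zero antiholomorphic form. Hence
\begin{equation}\label{eq:nonzero}
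\rw(X_0)|_Y\neq0 .
\end{equation}

\begin{lemma}\label{lem:surfaces}
There are disjoint standard surfaces $\Sigma_1,\ldots,\Sigma_N$ in $X_0\setminus Y$ which are homologous in $X_0$ to cycles of $Y$ spanning $H_2(Y,\Q)$.
\end{lemma}

\begin{proof}
The space $H_2(A,\Q)$ is spanned by totally real subtori, since being totally real is a non-empty open condition on a real plane. Translate finitely many of them away from the $2$-torsion points and lift them to $Y$. We get standard tori. Distinct small non-zero translations of the factor $A$ of $X_0$ make them disjoint from $Y$ and from each other.

It remains to represent the sixteen exceptional curves of $Y$. Each is homologous in $X_0$ to $\{a\}\times\PP^1$, where $\PP^1\subset K$ is the corresponding exceptional curve and $a$ is not $2$-torsion. This curve misses $Y$ and the tori. Near $\PP^1$, the surface $K$ is the minimal resolution $T^*\PP^1$ of $\C^2/\pm1$. So it suffices to find standard spheres in $T^*\C\times T^*\PP^1$ which are graphs over $\{0\}\times\PP^1$ and arbitrarily close to it.

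Consider the real analytic functions on $\PP^1$
$$t:=\frac{|z|^2}{1+|z|^2},\qquad x:=\frac{z}{1+|z|^2},\qquad u:=t\,\overline x+(1-t)\,x,\qquad v:=2(\overline x-x).$$
For $z\neq0,\infty$, we have $x=z(1-t)$ and $\overline x=t/z$. Thus $u=t^2/z+z(1-t)^2$ and $\db u=v\,\db t$. So $\xi:=du-v\,dt$ is a real analytic $(1,0)$-form on $\PP^1$. For small $\epsilon>0$, the map
$$(\epsilon t,\ \epsilon v,\ \epsilon^2\xi):\PP^1\rightarrow T^*\C\times T^*\PP^1$$
is a graph. It pulls the Liouville form back to $\epsilon^2(v\,dt+\xi)=\epsilon^2du$, so $\omega$ vanishes on it. The real functions $t$ and $iv$ are height functions for two perpendicular axes of the sphere and have no common critical point. So the map is nowhere holomorphic to first order, and its image is totally real.
\end{proof}

\begin{theorem}\label{th:four}
There is a non-compact connected complex symplectic manifold of dimension $4$ which admits no star product.
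\end{theorem}

\begin{proof}
Choose open neighbourhoods $V_j$ of the $\Sigma_j$ whose closures are disjoint and miss $Y$. By Lemma \ref{lem:standard}, we may assume that there is a symplectic embedding $\varphi_j$ of a neighbourhood of $\overline V_j$ into $\C^4$. Realize the homologies of Lemma \ref{lem:surfaces} by smooth $3$-chains. Let $Q\subset X_0$ be the union of $Y$, the $\Sigma_j$ and the supports of these chains.

The compact set $Q_j:=\varphi_j(Q\cap\partial V_j)$ misses $\varphi_j(\Sigma_j)$ and lies in the smooth image of a $3$-manifold. The real lines joining a point of $\varphi_j(\Sigma_j)$ to a point of $Q_j$ sweep out a set of measure zero, as $2+3+1<8$. So the cone over $\varphi_j(\Sigma_j)$ with a generic vertex misses $Q_j$. Let $O_j\subset\C^4$ be an open neighbourhood of this cone whose closure misses $Q_j$. Let $O\subset X_0$ be an open neighbourhood of $Q$ which misses the compact sets $\partial V_j\cap\varphi_j^{-1}(\overline O_j)$.

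Glue each $O_j$ to $O$ by $\varphi_j$, along $O\cap V_j\cap\varphi_j^{-1}(O_j)$. The graph of this gluing is closed in $O\times O_j$, because it does not change when $V_j$ is replaced by $\overline V_j$. The gluing regions for different $j$ are disjoint. So the result is a Hausdorff complex symplectic manifold. Let $X$ be the component containing $Y$, with a point outside $Y$ removed to ensure that it is not compact.

In the glued manifold each $\Sigma_j$ bounds its cone, and the chosen $3$-chains are still present. Removing a point does not affect $H_2$. So $H_2(Y,\Q)\rightarrow H_2(X,\Q)$ is zero, and so is the restriction $H^2(X,\C)\rightarrow H^2(Y,\C)$. On the other hand, $X$ agrees with $X_0$ near $Y$, so $\rw(X)|_Y\neq0$ by (\ref{eq:nonzero}). By Corollary \ref{cor:lag}, $X$ has no star product.
\end{proof}

Theorems \ref{th:compact} and \ref{th:four} together prove Theorem \ref{th:hol}.

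Two cases are not reached by these constructions. We do not know whether a compact example exists in dimension four. Also, our gluings are transcendental, and we do not know whether every smooth quasi-projective symplectic variety has a star product. Equation (\ref{eq:obs}) is the first condition to test in both cases.

\end{document}
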